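# Iwasawa's formula for Tate–Shafarevich groups at primes of arbitrary reduction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove growth formulas of Iwasawa type, with periodic coefficients, for every abelian variety over a number field, every prime $p$ and every $\mathbb Z_p$-extension. The formula for Selmer coranks is unconditional. The formula for Tate–Shafarevich groups holds whenever the coranks are bounded. The main tool is a Coleman map with values in overconvergent periods, defined over every ramified $\mathbb Z_p$-extension of every $p$-adic field.

## 1. Introduction

Let $A$ be an abelian variety of dimension $g$ over a number field $F$, and let $F_\infty=\bigcup F_n$ be a $\mathbb Z_p$-extension. Put
$$s_n=\operatorname{corank}\operatorname{Sel}_{p^\infty}(A/F_n),\qquad p^{e_n}=\big|\,\text{Ш}(A/F_n)[p^\infty]/\mathrm{div}\,\big| .$$
If $\text{Ш}(A/F_n)[p^\infty]$ is finite, then $p^{e_n}$ is its order and $s_n$ is the Mordell–Weil rank. A basic problem of Iwasawa theory is to describe these two sequences.

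### Previous results

For good ordinary reduction, Mazur's control theorem describes $s_n$, and gives $e_n=\mu p^n+\lambda n+\nu$ for $n\gg0$ when $s_n$ is bounded [Ma; Gr, Theorem 1.10]. See [Lee] for extensions. The control theorem fails at non-ordinary primes, where the known results concern special situations.

* For elliptic curves over $\mathbb Q$ with good supersingular reduction, in the cyclotomic tower, formulas depending on the parity of $n$ are due to Kurihara, Perrin-Riou, Kobayashi, Pollack and Sprung [Ku, PR, Ko, Po, Sp]. Lei–Lim [LL] treat mixed reduction types over certain number fields.
* Iovita and Pollack [IP] allow other towers, for curves with $a_p=0$, provided that $p$ splits completely in $F$ and the primes above it are totally ramified in $F_\infty$. Lei [Lei] extended their Coleman maps to modular forms. Işık and Lei [IL2] treat supersingular varieties of $\mathrm{GL}_2$-type under the same splitting hypothesis and a cotorsion hypothesis.
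* Anticyclotomic towers of imaginary quadratic fields are treated in [LLM, BKO, IL1].
* For ramified base fields, and for general supersingular abelian varieties, there are upper bounds and boundedness criteria for ranks [Ki, LP].
* At additive, potentially supersingular primes the problem was open even for elliptic curves over $\mathbb Q$ in the cyclotomic tower. See [LPP] for a conjecture on the analytic side. Forrás and Lei [FL] recently treated curves with complex multiplication by $\mathbb Q(i)$ or $\mathbb Q(\sqrt{-3})$ at inert primes $p\ge5$, under some further conditions.

### New results

**Theorem A.** *Let $A$, $F$, $p$ and $F_\infty/F$ be arbitrary.*

(a) *The sequence of integers $(s_n-s_{n-1})/(p^n-p^{n-1})$ is eventually periodic.*

(b) *If $s_n$ is bounded, there are $\lambda\in\mathbb Q$ and periodic sequences $\mu_n,\nu_n\in\mathbb Q$ such that*
$$e_n=\mu_np^n+\lambda n+\nu_n\qquad(n\gg0).$$

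There is no hypothesis on the reduction of $A$, on the ramification of $p$ in $F$, or on the decomposition of primes in $F_\infty$. The prime $2$ is allowed. In the ordinary case, the hypothesis of (b) is equivalent to Mazur's cotorsion hypothesis. We make no claim about $e_n$ when $s_n$ is unbounded, and we do not relate the invariants to $p$-adic $L$-functions.

**Corollary B.**

1. *Let $A$ be an elliptic curve over $\mathbb Q$, or any quotient of a modular Jacobian $J_1(M)$ over $\mathbb Q$. Then the formula in (b) holds unconditionally, for every $p$, along the cyclotomic $\mathbb Z_p$-extension of every abelian number field.*
2. *Let $A/\mathbb Q$ be an elliptic curve with good reduction at $p$ and $a_p=0$. Let $F$ be any number field, and suppose that all primes above $p$ ramify in $F_\infty$. Then the sequences in Theorem A have period dividing $2$.*

Part 2 removes the splitting hypothesis from the growth formulas of Iovita and Pollack.

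To state the local input, let $C=\mathbb C_p$, with $v(p)=1$. Fix primitive $p^n$-th roots of unity $\zeta_n$ with $\zeta_{n+1}^p=\zeta_n$. The cyclotomic character $\chi$ has Hodge–Tate weight $1$. For a $\mathbb Z_p$-extension with group $\Gamma$ and generator $\gamma$, write
$$\Lambda=\mathbb Z_p[[\Gamma]]=\mathbb Z_p[[X]],\qquad\gamma=1+X,\qquad\omega_n=\gamma^{p^n}-1.$$

Let $K/\mathbb Q_p$ be finite and let $L=\bigcup K_n$ be a totally ramified $\mathbb Z_p$-extension of $K$. Define the resolvent
$$r_n:K_n\to C,\qquad r_n(x)=\sum_{i=0}^{p^n-1}\zeta_n^{-i}\gamma^ix .$$
Let $V$ be a $p$-adic representation of $G_K$ with lattice $T$, and put $H^1_{\rm Iw}(L/K,V)=\mathbb Q_p\otimes\varprojlim H^1(K_n,T)$. By Tate's theorem [Ta, §3], $H^1(K_n,C)=K_n\cdot\log\chi$. So for $h\in\operatorname{Hom}_{G_K}(V,C)$ we can define
$$\exp_h^*:H^1(K_n,V)\to K_n\quad\text{by}\quad h_*z=\exp_h^*(z)\log\chi .$$
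For de Rham $V$ with non-negative weights, these maps are the coordinates of the dual of the Bloch–Kato exponential [Ka1, II.1.4.1]. We extend $h$ linearly to $C\otimes V$. The period ring $\mathbf B^\dagger$, its element $[\epsilon]$ and its specialisations $\theta_n$ are recalled in §2.

**Theorem C.** *Let $L/K$ be as above and let $E/K$ be finite. There are constants $\kappa_n\in C^\times$, defined for $n\gg0$, with the following property. Let $V$ be any representation of $G_K$ with Hodge–Tate weights in $\{0,1\}$ that is semistable over $E$. Then there is a $\Lambda$-linear map*
$$\operatorname{Col}:H^1_{\rm Iw}(L/K,V)\to\mathbf B^\dagger\otimes_{\mathbb Q_p}V,$$
*where $\gamma$ acts on the target as multiplication by $[\epsilon]$, such that for all $h$, all $z$ and all $n\gg0$,*
$$h\big(\theta_n\operatorname{Col}(z)\big)=\kappa_n\,r_n\big(\exp^*_h(z_n)\big).$$

The maps $h$ do not depend on $n$. Periodicity arises because Frobenius permutes the constituents of $V$ as a representation of inertia (Lemma 2.1). For $a_p=0$ there are two constituents, which accounts for the classical signs $\pm$.

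The shape of Theorem C was suggested by the cyclotomic reciprocity law of Cherbonnier–Colmez [CC] and by Colmez's operations on $(\varphi,\Gamma)$-modules [Co]. Its proof (§§3–4) rests on Tate's normalised traces. The bookkeeping in §6 follows Perrin-Riou [PR] and Kobayashi [Ko, §10].

## 2. Periods and periodicity

Let $C^\flat$ be the tilt of $C$, with valuation $v^\flat$. Put
$$\epsilon=(\zeta_n)_n,\qquad\bar\pi=\epsilon-1,\qquad\pi=[\epsilon]-1,\qquad t=\log[\epsilon],\qquad\alpha=v^\flat(\bar\pi)=\frac p{p-1}.$$
Thus $v(\zeta_n-1)=\alpha/p^n$. For $s>0$, let $\mathbf A^s$ be the ring of all $x=\sum_{k\ge0}p^k[x_k]\in W(C^\flat)$ with $v^\flat(x_k)+ks\to\infty$. It is complete for the multiplicative valuation
$$v_s(x)=\min_k\,(v^\flat(x_k)+ks).$$
Put $\mathbf B^\dagger=\bigcup_s\mathbf A^s[1/p]$. Let $\mathbf R^s$ be the completion of $\mathbf A^s[1/p]$ for the family $(v_{s'})_{s'\ge s}$.

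The Galois action on these rings is continuous and isometric, and $v_{ps}(\varphi x)=p\,v_s(x)$. For $p^n\ge s$, the map $\theta_n=\theta\circ\varphi^{-n}:\mathbf R^s\to C$ is defined, and $v(\theta_nx)\ge p^{-n}v_{p^n}(x)$. We use two standard facts [FF, Chapters 1–2; KL, §5.2; Be, §2].

**(P1)** For $x\in\mathbf R^s$, the function $s'\mapsto v_{s'}(x)$ is concave. If $v_{s'}(x)/s'$ is bounded below, then $x\in\mathbf B^\dagger$.

**(P2)** If $s$ is a power of $p$, then $x\in t\mathbf R^s$ if and only if $\theta_nx=0$ for all $n$ with $p^n\ge s$.

Suppose $x=\sum_{k\ge k_1}p^k[x_k]\in\mathbf B^\dagger$ with $x_{k_1}\ne0$. Since $v^\flat(x_k)$ is bounded below by an affine function of $k$, the first term of $\theta_nx$ eventually dominates:
$$v(\theta_nx)=k_1+p^{-n}v^\flat(x_{k_1})\qquad(n\gg0).\tag{2.1}$$
In particular, an element of $\mathbf B^\dagger$ is determined by its values $\theta_nx$ for $n\gg0$.

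**Lemma 2.1.** *Let $W$ be a Hodge–Tate representation of an open subgroup of $G_{\mathbb Q_p}$. Let $h:C\otimes W\to C^a$ be a linear surjection whose kernel is the sum of the components of non-zero weight. Let $y\in\mathbf B^\dagger\otimes W$.*

*There is $m\ge1$ such that, on each residue class of $n$ modulo $m$, either $h(\theta_ny)=0$ for all large $n$, or $h(\theta_ny)\ne0$ for all large $n$. In the second case, if $a=1$, there are $b,b'\in\mathbb Q$ with $v(h(\theta_ny))=b+b'p^{-n}$ for all large $n$ in the class.*

*If $\ker h$ is defined over the unramified extension $\mathbb Q_{p^m}$, then this $m$ works.*

*Proof.* The field $\breve{\mathbb Q}_p=W(\bar{\mathbb F}_p)[1/p]$ lies in both $\mathbf B^\dagger$ and $C$. On it $\theta_n=\sigma^{-n}$, where $\sigma$ is the Frobenius. The inertia group $I$ acts linearly on $\breve W=\breve{\mathbb Q}_p\otimes W$ and commutes with $\sigma\otimes1$.

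Put $W_1=\breve W\cap\ker h$. By functoriality of the Hodge–Tate decomposition, $W_1$ is the largest $I$-submodule of $\breve W$ none of whose Jordan–Hölder factors has $0$ as a weight. Now $\sigma$ permutes the finitely many isomorphism classes of factors of $\breve W$. Hence $\sigma^mW_1=W_1$ for some $m$, and $W_1$ is defined over $\mathbb Q_{p^m}$.

Let $w_i:W\to\mathbb Q_{p^m}$ be a basis of the annihilator of $W_1$. Then $h=\sum c_iw_i$, where the $c_i\in C^a$ are linearly independent over $\breve{\mathbb Q}_p$. Therefore
$$h(\theta_ny)=\sum_ic_i\,\theta_n(y_i),\qquad y_i=(1\otimes\sigma^nw_i)(y)\in\mathbf B^\dagger,$$
and the $y_i$ depend only on $n$ modulo $m$. If $\ker h$ is defined over $\mathbb Q_{p^m}$, the $c_i$ form a basis of $C^a$, and (2.1) finishes the proof.

In general, fix a class modulo $m$ in which some $y_i\ne0$. We may assume $a=1$. Indeed, compose $h$ with a linear form whose coefficients are linearly independent over the field generated by $\breve{\mathbb Q}_p$ and the coordinates of the $c_i$.

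The $\breve{\mathbb Q}_p$-span of the $c_i$ has an orthogonal basis $(c_j')$ with $0\le v(c'_j)<1$. These valuations are distinct, because $C$ and $\breve{\mathbb Q}_p$ have the same residue field. Writing $c_i=\sum_ja_{ij}c_j'$, we get
$$h(\theta_ny)=\sum_jc'_j\,\theta_n(y_{j,n}),\qquad y_{j,n}=\sum_i\sigma^n(a_{ij})\,y_i .$$
After scaling, we may assume $a_{ij}\in W(\bar{\mathbb F}_p)$ and $y_i\in\mathbf A^s$. Then $v_s(y_{j,n})\ge-B$, with $B$ independent of $n$. Since $(a_{ij})$ is invertible, there is $k_0$ such that for every $n$ some $y_{j,n}$ is non-zero modulo $p^{k_0}$. Refine the residue class so that all $y_{j,n}\bmod p^{k_0}$ are independent of $n$.

Expand $y_{j,n}=\sum_kp^k[y_{j,n,k}]$. The term of $h(\theta_ny)$ indexed by $(j,k)$ has valuation
$$v(c_j')+k+p^{-n}v^\flat(y_{j,n,k}).$$
For $k\ge k_0$ this is at least $k_0-o(1)$, uniformly in $k$. For $k<k_0$ the digits $y_{j,n,k}$ do not depend on $n$. Exactly one non-zero digit minimises $v(c_j')+k$, and the minimum is less than $k_0$. That term dominates for large $n$. ∎

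## 3. Interpolation of resolvents

### 3.1. A tube around $X=\pi$

Fix a finite extension $E/\mathbb Q_p$, and put $H_E=G_{E(\mu_{p^\infty})}$. By the theory of the field of norms [Wi], the separable closure of $\mathbb F_p((\bar\pi))$ in $C^\flat$ has Galois group $H_{\mathbb Q_p}$. Choose in it an integral element $\bar b$ with stabiliser $H_E$. Lift its minimal polynomial to a monic $f(X,Y)\in\mathbb Z_p[[X]][Y]$, and put $\delta_f=v^\flat(\partial_Yf(\bar\pi,\bar b))$.

Choose an integer $c\ge3$ so large that
$$\chi(G_E)\supset1+p^c\mathbb Z_p,\qquad p^{c-1}\alpha>2\delta_f,\qquad v^\flat(\sigma\bar b-\bar b)>\delta_f\ \text{ for all }\sigma\in G_{E(\zeta_c)} .$$
Put $N=c+3$ and $d=(p^{c-1}+p^{c-2})\alpha$. Then
$$4\alpha\le d<p^c\alpha\le p^N/4 .\tag{3.1}$$
For $s\ge p^N$ define
$$\mathcal N^s=\Big\{\sum_{k\ge0}x_k(X-\pi)^k:\ x_k\in\mathbf A^s,\ v_s(x_k)+kd\to\infty\Big\},$$
with the Gauss valuation $v_s=\min_k(v_s(x_k)+kd)$. This ring has the following structures.

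* For $\sigma\in G_{E(\zeta_c)}$ we have $v_s(\sigma\pi-\pi)\ge p^c\alpha>d$. So $G_{E(\zeta_c)}$ acts continuously and isometrically on $\mathcal N^s$, *fixing $X$*.
* We have $v_s(X/[\bar\pi]-1)\ge d-\alpha$. So $X$ is a unit of valuation $\alpha$. Let $\mathcal O^s$ be the closure of $\mathbb Z_p[X^{\pm1}]$ in $\mathcal N^s$. It receives a continuous map from $\mathbb Z_p[[X]]$.
* Setting $X=\pi$ gives a homomorphism $\operatorname{ev}:\mathcal N^s\to\mathbf A^s$ that does not decrease $v_s$.
* Let $p^n\ge s$ and $\Psi_n=(1+X)^{p^{n-c}}-\zeta_c$. Every root $\zeta-1$ of $\Psi_n$ satisfies $v(\zeta-\zeta_n)>d/p^n$. So $\theta_n$ extends to an equivariant homomorphism $\Theta_n:\mathcal N^s\to C[X]/\Psi_n$. Its value at $X=\zeta_n-1$ is $\theta_n\circ\operatorname{ev}$.

The ring $\mathcal E_n=E(\zeta_c)[X]/\Psi_n$ is a field. We embed it in $C$ by $X\mapsto\zeta_n-1$, with image $E(\zeta_n)$. Let $\mathcal Q_n\cong\mathbb Q_p(\zeta_n)$ be the subfield generated over $\mathbb Q_p$ by $X$. Then $[\mathcal E_n:\mathcal Q_n]=\deg f$ and $\Theta_n(\mathcal O^s)=\mathcal Q_n$.

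**Lemma 3.1.** *There is $\beta\in\mathcal N^{p^N}$ with $v_{p^N}(\beta)\ge0$ and $f(X,\beta)=0$, such that $\mathcal E_n=\mathcal Q_n(\Theta_n\beta)$ for $n\gg0$.*

*Proof.* The element $f(X,[\bar b])$ has valuation at least $d>2\delta_f$, and $\partial_Yf(X,[\bar b])$ is a unit of valuation $\delta_f$. By Hensel's lemma there is a unique root $\beta$ with $v_{p^N}(\beta-[\bar b])>\delta_f$. By uniqueness and the choice of $c$, it is fixed by $G_{E(\zeta_c)}$. Hence $\Theta_n\beta\in\mathcal E_n$.

The element $b=\operatorname{ev}\beta$ reduces to $\bar b$ modulo $p$, so it has $\deg f$ distinct conjugates under $H_{\mathbb Q_p}$. By (2.1), so does $\theta_nb$ for $n\gg0$. ∎

### 3.2. Division by $\gamma-1-X$

Put $\eta=\alpha/p^N=v(\zeta_N-1)$. Call a totally ramified $\mathbb Z_p$-extension $L/K$ *deep* if $K\supset E(\zeta_N)$ and the normalised traces $t_i:L\to K_i$ satisfy
$$v(t_ix)\ge v(x)-\eta\qquad(i\ge0,\ x\in L).$$
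In any ramified $\mathbb Z_p$-extension, $p^{-1}\operatorname{Tr}_{K_{i+1}/K_i}$ lowers valuations by $O(p^{-i})$ [Ta, §3.1]. So the trace condition always holds after replacing the base by a high enough layer.

For the rest of §3, let $L/K$ be deep, and put $r=[K:\mathbb Q_p(\zeta_c)]$. We first work over $\hat L$. Put $\delta_0=(\zeta_4-1)(\zeta_5-1)$, which has valuation $d_0=d/p^N$. Give the Tate algebra $\hat L\langle S\rangle$ its Gauss valuation, let $\gamma$ act on coefficients, and put $X_0=\zeta_N-1+\delta_0S$.

**Lemma 3.2.** *There are $u_1^0,\dots,u_r^0\in\mathcal O_L$ such that every $x\in\hat L\langle S\rangle$ with $v(x)\ge0$ can be written*
$$x=(\gamma-1-X_0)y+\sum_if_i(X_0)u_i^0+x',$$
*with $v(y)\ge-d_0-\eta$, $\ f_i\in X^{-1}\mathbb Z_p[X]$ and $v(x')\ge d_0-2\eta$.*

*Proof.* For $j\ge N$, Kummer theory shows that each eigenspace of $\gamma^{p^{j-N}}$ on $K_j$ has the form $wK_{j-N}$. The field $L$ is the direct sum of

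* all these eigenspaces for $j=N$, and
* for each $j>N$, those whose eigenvalue is a primitive $p^N$-th root of unity.

The projection onto a summand is $x\mapsto w\,t_{j-N}(x/w)$. It lowers valuations by at most $\eta$.

Let $P\subset K_N$ be the sum of the $\gamma$-eigenspaces with eigenvalue in $\zeta_N\mu_{p^3}$. Let $P'$ be the closure of the sum of all the other summands. Then $\hat L=P\oplus P'$, and both projections lower valuations by at most $\eta$.

On $P$, the operator $\gamma-\zeta_N$ raises valuations by at least $\alpha/p^3-\eta\ge d_0$. On a summand of $P'$ with $j=N$, it is a scalar of valuation at most $\alpha/p^4$. On a summand with $j>N$, it divides $\gamma^{p^{j-N}}-\zeta_N^{p^{j-N}}$ in $\mathcal O_K[\gamma]$, and the latter acts as a scalar of valuation $\eta$. So $\gamma-\zeta_N$ is invertible on $P'$, and its inverse lowers valuations by at most $\alpha/p^4+\eta<d_0$.

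We have $\gamma-1-X_0=(\gamma-\zeta_N)-\delta_0S$. On $P'\langle S\rangle$, a geometric series inverts this operator with loss less than $d_0$. On $P\langle S\rangle$ it equals $-\delta_0(S-J)$, where $J=(\gamma-\zeta_N)/\delta_0$ does not lower valuations. Division by $S-J$ loses nothing and leaves a remainder in $P$. Thus
$$x=(\gamma-1-X_0)y+x_1,\qquad v(y)\ge-d_0-\eta,\quad x_1\in P,\quad v(x_1)\ge-\eta .$$

The space $P$ has dimension $p^3[K:\mathbb Q_p(\zeta_N)]=r$ over $\mathbb Q_p(\zeta_N)\subset K$. Let $(u_i^0)$ be a $\mathbb Z_p[\zeta_N]$-basis of $P\cap\mathcal O_L$. Then $x_1=\sum f_i(\zeta_N-1)u_i^0$ with $f_i\in X^{-1}\mathbb Z_p[X]$. Finally, $v\big(f_i(X_0)-f_i(\zeta_N-1)\big)\ge d_0-2\eta$. ∎

We now lift this to $\mathcal N_L^s=(\mathcal N^s)^{G_L}$. The field $\hat L$ is perfectoid, so $\theta_N$ induces an isomorphism
$$\mathcal O_{L^\flat}/\{v^\flat\ge p^N\}\cong\mathcal O_L/p .$$
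Choose $\varpi,\delta\in\mathcal O_{L^\flat}$ lifting $\zeta_N-1$ and $\delta_0$, and $u_i\in W(\mathcal O_{L^\flat})$ lifting $u_i^0$. Then $v^\flat(\delta)=d$ and $v_s([\varpi]-\pi)\ge p^N$. With $S=(X-[\varpi])/[\delta]$, it follows that
$$\mathcal N_L^s=(\mathbf A^s)^{G_L}\langle S\rangle .$$
Since $\gamma$ fixes $\zeta_N$ and $\delta_0$,
$$v_s(\gamma S-S)\ge p^N-d\ge2d .\tag{3.2}$$

**Lemma 3.3.** *Put $B=d+2\alpha$. For every $s\ge p^N$, every $x\in\mathcal N_L^s$ can be written*
$$x=(\gamma-1-X)y+\sum_if_iu_i,\qquad y\in\mathcal N_L^s,\quad f_i\in\mathcal O^s,\tag{3.3}$$
*with $v_s(y),\,v_s(f_i)\ge v_s(x)-B$.*

*Proof.* First let $x\in W(\mathcal O_{L^\flat})[S]$. The map $\theta_N$ induces a surjection $W(\mathcal O_{L^\flat})[S]\to(\mathcal O_L/p)[S]$ sending $X$ to $X_0$. If the image of an element has valuation at least $w$, where $w\le1$, then the element has $v_s\ge p^Nw$.

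Apply Lemma 3.2 to the polynomial obtained by applying $\theta_N$ to the coefficients of $x$. Multiply the resulting identity by $X_0^a$, where $a=1+d/\alpha\in\mathbb Z$. All terms become integral, and the error has valuation at least $2d_0-\eta$.

Lift $X_0^ay\bmod p$ to $y_1\in W(\mathcal O_{L^\flat})[S]$. By (3.2), the true action of $\gamma$ on $y_1$ differs from the action on coefficients by a term of valuation at least $2d$. Hence
$$v_s\Big(X^ax-(\gamma-1-X)y_1-X^a\sum_if_i(X)u_i\Big)\ge2d-\alpha .$$
Divide by $X^a$, which is fixed by $\gamma$. This solves (3.3) up to an error of valuation at least $d-2\alpha\ge2\alpha$, with $y$ and the $f_i$ of valuation at least $-d-\alpha$.

A general $x$ is a convergent sum of monomials $p^k[z]S^j$, each of valuation at least $v_s(x)$. For such a monomial, choose $e\in\mathbb Z$ with $0\le v^\flat(z\varpi^{-e})<\alpha$. Then
$$p^k[z]S^j=p^kX^e\cdot[z\varpi^{-e}]S^j\cdot([\varpi]/X)^e ,$$
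and the last factor differs from $1$ by an element of valuation at least $d-\alpha\ge\alpha$. Apply the first case to $[z\varpi^{-e}]S^j$, multiply by $p^kX^e$, and sum. This solves (3.3), with the stated bounds, up to an error of valuation at least $v_s(x)+\alpha$. Now iterate. ∎

### 3.3. The interpolating functional

For $n\ge N$ put $\Pi_n=K_n/(\gamma^{p^{n-c}}-\zeta_c)K_n$. With $X$ acting as $\gamma-1$, this is a $K[X]/\Psi_n$-module, hence an $\mathcal E_n$-vector space. By Kummer theory it is a line over $K_{n-c}$, so
$$\dim_{\mathcal Q_n}\Pi_n=r .$$
The resolvent $r_n$ factors through an $\mathcal E_n$-linear map $\Pi_n\to C$. Define
$$\operatorname{pr}_n:\hat L[X]/\Psi_n\to\Pi_n,\qquad\sum x_kX^k\mapsto\sum(\gamma-1)^kt_n(x_k).$$
This map is $\mathcal E_n$-linear and kills the image of $\gamma-1-X$.

**Proposition 3.4.** *There are a power $s$ of $p$ and an additive map $\mathcal L:\mathcal N_L^s\to(\mathbf A^s)^r$ with the following properties.*

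1. *$v_{s'}(\mathcal Lx)\ge v_{s'}(x)-B$ for all $s'\ge s$.*
2. *For $p^n\ge s$ we have $\theta_n\circ\mathcal L=\mathcal L_n\circ\operatorname{pr}_n\circ\,\Theta_n$. Here $\mathcal L_n:\Pi_n\to C^r$ is $\mathcal E_n$-linear, and its coordinates span $\operatorname{Hom}_{\mathcal E_n}(\Pi_n,C)$ over $C$.*
3. *$\mathcal L$ kills $(\gamma-1-X)\mathcal N_L^s$. It is $\Lambda$-linear via $X\mapsto\pi$, and $W(k_E)$-linear, where $k_E$ is the residue field of $E$.*

*Proof.* The map $\operatorname{pr}_n\Theta_n$ is surjective, since $\theta_n$ maps $(\mathbf A^s)^{G_L}$ onto $\hat L$. By (3.3), the images of $u_1,\dots,u_r$ span $\Pi_n$ over $\mathcal Q_n$. Since the dimension is $r$, they form a basis. So in (3.3), the elements $\Theta_n(f_i)$ are the coordinates of $\operatorname{pr}_n\Theta_n(x)$.

By (2.1), the vector $\mathcal M(x)=(\operatorname{ev}f_i)_i$ therefore depends only on $x$. It is additive in $x$ and does not change when $s$ is increased. Applying Lemma 3.3 with $s'$ in place of $s$ shows that $\mathcal M$ satisfies (1).

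Take $s$ so large that Lemma 3.1 holds whenever $p^n\ge s$. Write $f(\pi,Y)/(Y-b)=\sum b_kY^k$, where $b=\operatorname{ev}\beta$, and put
$$\mathcal L(x)=\sum_kb_k\,\mathcal M(\beta^kx).$$
Since $\beta$ and the $b_k$ have non-negative valuation, (1) holds. The formula in (2) holds with
$$\mathcal L_n(w)=\sum_k\Theta_n(\beta)^kw\otimes\theta_n(b_k)\ \in\ \Pi_n\otimes_{\mathcal Q_n}C=C^r .$$
By Lemma 3.1, $\sum\Theta_n(\beta)^k\otimes\theta_n(b_k)$ is a non-zero multiple of the idempotent of $\mathcal E_n\otimes_{\mathcal Q_n}C$ attached to our embedding $\mathcal E_n\subset C$. This proves (2).

By (2), each identity in (3) holds after applying $\theta_n$, for all large $n$. It therefore holds by (2.1). ∎

### 3.4. Descent to $L$

Let $\hat{\mathcal N}$ be the completion of $\mathcal N^s[1/p]$ for the family $(v_{s'})_{s'\ge s}$. It contains $\mathbf R^s$, and $\operatorname{ev}$ and $\Theta_n$ extend to it.

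**Lemma 3.5.** *For every lattice $T$ in a $p$-adic representation of $G_L$, we have $H^1(G_L,T\otimes\mathcal N^s)=0$. Moreover $\mathcal N^s_L[1/p]$ is dense in $\hat{\mathcal N}^{G_L}$.*

*Proof.* This is Tate's argument. Let $L'/L$ be finite Galois. Choose $\bar\xi\in L'^\flat$ of trace $1$. Taking $p$-power roots, we may assume $v^\flat(\bar\xi)>-1$. Then $v_s(\operatorname{Tr}[\bar\xi]-1)>0$. So $\xi=[\bar\xi]/\operatorname{Tr}[\bar\xi]$ has trace $1$, and $v_{s'}(\xi)\ge-1$ for all $s'\ge s$.

Let $(z_\sigma)$ be a continuous cocycle with values of valuation at least $w$. Choose $L'$ so that its values on $G_{L'}$ have valuation at least $w+2$. Add the coboundary of $\sum_{\sigma\in G_L/G_{L'}}\sigma(\xi)z_\sigma$, an element of valuation at least $w-1$. The new cocycle has valuation at least $w+1$. Iterating proves the first claim.

Elements of $\mathcal N^s[1/p]$ fixed by an open subgroup of $G_L$ are dense in $\hat{\mathcal N}$, because the algebraic closure of $L^\flat$ is dense in $C^\flat$. If such an element $x'$ approximates an invariant $x$, then $\operatorname{Tr}(\xi x')$ approximates $\operatorname{Tr}(\xi x)=x$. ∎

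So $\mathcal L$ extends by continuity to $\hat{\mathcal N}^{G_L}\to(\mathbf R^s)^r$, and Proposition 3.4 holds for the extension.

## 4. Proof of Theorem C

In Steps 1–4 we suppose that $L/K$ is deep, so that $E\subset K$, and that $V$ is a semistable representation of $G_E$ with weights in $\{0,1\}$. Step 5 treats the situation of the theorem.

**Step 1: cocycles.** Let $\psi:G_K\to\Gamma\cong\mathbb Z_p$ be the character with $\psi(\gamma)=1$. Both $\psi$ and $\log\chi$ generate $H^1(K,C)$ [Ta, §3]. So $\log\chi=w_L\psi$ in this group, for some $w_L\in K^\times$.

By Shapiro's lemma, $\varprojlim H^1(K_n,T)=H^1(K,T\otimes\Lambda)$, where $\sigma\in G_K$ acts on $\Lambda$ as multiplication by $(1+X)^{-\psi(\sigma)}$. Twist the action on $\mathcal N^s$ in the same way. By Lemma 3.5, the image of a class $z$ in $H^1(K,T\otimes\mathcal N^s)$ is inflated from $\Gamma$. Let
$$y\in(T\otimes\mathcal N^s)^{G_L}$$
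be the value at $\gamma$ of a representing cocycle. It is well defined modulo the image of $\gamma-1-X$. We claim that
$$\operatorname{pr}_n\big(h(\Theta_ny)\big)=p^nw_L\exp_h^*(z_n)\quad\text{in }\Pi_n .\tag{4.1}$$

Let $x\in K_n$ denote the right side. Consider the cocycle of $\Gamma$ in $\hat L[X]/\omega_n$ whose value at $\gamma$ is the constant $x$. Its value at $\gamma^{p^n}$ is $\sum_{i<p^n}(1+X)^{-i}\gamma^ix$. So under Shapiro's isomorphism it corresponds to the cocycle $\gamma^{p^n}\mapsto x$, which represents $h_*z_n\in H^1(K_n,C)$. Reduce modulo $\Psi_n$. Injectivity of inflation then gives (4.1).

**Step 2: the period matrix.** Put $B^+=\bigcap_k\varphi^kB^+_{\rm cris}\subset\mathbf R^s$ and $\ell=\log[\bar\pi]\in B_{\rm st}$, so that $\varphi\ell=p\ell$. Let $E_0=W(k_E)[1/p]$. Since the weights of $V$ are non-negative,
$$D:=\operatorname{Hom}_{G_E}(V,B_{\rm st})=\operatorname{Hom}_{G_E}(V,B^+[\ell])$$
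by [Be, §3.2]. Fix a basis of $T$, and let $U$ be the square matrix whose rows form an $E_0$-basis of $D$. The weights of $V^*(1)$ are also non-negative, so $U'=tU^{-1}$ has entries in $B^+[\ell]$ too.

Frobenius and monodromy preserve $D$. So for $k\in\mathbb Z$,
$$\varphi^kU=P_kU,\qquad dU/d\ell=\mathsf NU,$$
with $P_k$ invertible and $\mathsf N$ nilpotent, both with entries in $E_0$.

Extend $\theta_n$ equivariantly to $B^+[\ell]$ by $\theta_n\ell=\log\theta_n[\bar\pi]$, where $\log p=0$. The rows of $\theta_nU$ span $\operatorname{Hom}_{G_E}(V,C)$ over $E$. For $n=0$, this is the surjection from $E\otimes_{E_0}D$ to its $\operatorname{gr}^0$. The general case follows from $\theta_n=\theta_0\varphi^{-n}$.

Let $\mathbf h$ be a matrix whose rows form an $E$-basis of $\operatorname{Hom}_{G_E}(V,C)$. By the Hodge–Tate decomposition, these rows are independent over $C$.

Define an equivariant homomorphism of $B^+$-algebras
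$$j:B^+[\ell]\to\hat{\mathcal N},\qquad\ell\mapsto\log([\bar\pi]/X).$$
Then $\Theta_nj(\ell)=\theta_n\ell-l_n$, where $l_n\in\mathcal Q_n$ corresponds to $\log(\zeta_n-1)$. Therefore
$$\Theta_n(jU)=\exp\big(-l_n\theta_n(\mathsf N)\big)\,\theta_n(U)=M_n\mathbf h,\tag{4.2}$$
where $M_n$ is a matrix over $\mathcal E_n$ with independent columns.

**Step 3: division by $t$.** In Steps 3 and 4 we work with one coordinate of $\mathcal L$ at a time. Put
$$U_1=\operatorname{ev}(jU),\qquad U_1'=\operatorname{ev}(jU'),\qquad\mathbf w=\mathcal L(jU\cdot y).$$
Then $U_1U_1'=U_1'U_1=t$. By (4.2) and Proposition 3.4(2), for $p^n\ge s$,
$$\theta_n\mathbf w=M_n\,\mathcal L_n\operatorname{pr}_n(\mathbf h\,\Theta_ny),\qquad\theta_nU_1=M_n\mathbf h .\tag{4.3}$$
As $\mathbf h$ is surjective over $C$, the vector $\theta_n\mathbf w$ lies in the image of $\theta_nU_1$. It is therefore killed by $\theta_nU_1'$. By (P2),
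$$\operatorname{Col}'(z):=t^{-1}U_1'\mathbf w\ \in\ \mathbf R^s\otimes V .$$
By Proposition 3.4(3), this is independent of the choice of $y$ and is $\Lambda$-linear in $z$. It satisfies $U_1\operatorname{Col}'(z)=\mathbf w$. Apply $\theta_n$, cancel $M_n$ in (4.3), and use (4.1). For all $h\in\operatorname{Hom}_{G_E}(V,C)$ we obtain
$$h\big(\theta_n\operatorname{Col}'(z)\big)=\mathcal L_n\big(p^nw_L\exp_h^*(z_n)\big).\tag{4.4}$$

**Step 4: boundedness.** For fixed $a\in B^+[\ell]$, we claim that
$$v_{p^ks}(j\varphi^ka)\ge-O(p^k)\qquad(k\ge0).$$
For $a\in B^+$ the left side is $p^kv_s(a)$. It remains to treat $a=\ell$. Write $[\bar\pi]/X=1+u$, where $v_{s'}(u)\ge1$ for all $s'\ge s$. The term $\pm p^ku^i/i$ of $j\varphi^k\ell$ has valuation at least
$$i+(k-v(i))p^ks\ \ge\ p^k\Big(x-s\,\frac{\ln x}{\ln p}\Big),\qquad x=i/p^k .$$
The function in parentheses is bounded below for $x>0$. This proves the claim.

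We have $\varphi^kU=P_kU$ and $\varphi^kU'=p^kU'P_k^{-1}$. Since $\mathcal L$ is $E_0$-linear,
$$\varphi^k(t)\operatorname{Col}'(z)=\operatorname{ev}(j\varphi^kU')\cdot\mathcal L\big(j\varphi^kU\cdot y\big).$$
Also $v_{p^ks}(y)\ge v_s(y)$ and $v_{p^ks}(\varphi^kt)=p^kv_s(t)$. The claim and Proposition 3.4(1) now give $v_{p^ks}(\operatorname{Col}'z)\ge-O(p^k)$. By (P1), $\operatorname{Col}'(z)\in\mathbf B^\dagger\otimes V$.

Taking all coordinates of $\mathcal L$, we obtain a map $\operatorname{Col}'$ to $(\mathbf B^\dagger\otimes V)^r$ satisfying (4.4).

**Step 5: the general case.** Let $L/K$ and $E\supset K$ be as in the theorem. Put $K'=E(\zeta_N)K_m$ and $L'=LK'$. For large $m$, the extension $L'/K'$ is deep, and its Galois group is identified with $\Gamma^{p^m}$. Take $\gamma^{p^m}$ as its generator. Then $w_{L'}=p^mw_L\in K^\times$.

A class $z$ over $L/K$ gives a class $z'=(\operatorname{res}z_{m+n})_n$ over $L'/K'$. Put
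$$\operatorname{Col}(z)=\sum_{i=0}^{p^m-1}[\epsilon]^{-i}\,\varphi^m\operatorname{Col}'\big((\gamma^iz)'\big).$$
This map is $\Lambda$-linear. By (4.4), for $h\in\operatorname{Hom}_{G_K}(V,C)$,
$$h(\theta_n\operatorname{Col}z)=p^nw_L\,\mathcal L_n^\natural(\exp_h^*z_n),\qquad\mathcal L_n^\natural(x)=\sum_{i=0}^{p^m-1}\zeta_n^{-i}\mathcal L_{n-m}(\gamma^ix).$$
The map $\mathcal L^\natural_n:K_n\to C^r$ is $K$-linear, and $\mathcal L_n^\natural\gamma=\zeta_n\mathcal L^\natural_n$. By the normal basis theorem, it is $r_n$ times a vector in $C^r$.

This vector is non-zero. Indeed, by Proposition 3.4(2), some linear combination of the coordinates of $\mathcal L_{n-m}$ is the resolvent of $K'_{n-m}/K'$. The same combination of the coordinates of $\mathcal L_n^\natural$ is $r_n$.

We have proved the formula of the theorem with non-zero vectors $\kappa_n\in C^r$ that do not depend on $V$. It remains to select one coordinate. Take $V=\mathbb Q_p$. The map $\exp^*:H^1(K_n,\mathbb Q_p)\to K_n$ is onto, and the image of $H^1_{\rm Iw}$ in $H^1(K_n,\mathbb Q_p)$ has bounded codimension (see (6.1)). On the other hand, $\ker r_n$ has codimension at least $p^n-p^{n-1}$ over $\mathbb Q_p$.

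So some coordinate of some $\operatorname{Col}(z)$ is non-zero. By (2.1), the same coordinate of $\kappa_n$ is non-zero for all $n\gg0$. Project to that coordinate. ∎

## 5. Local volumes

Call a sequence *regular* if for $n\gg0$ it equals $\mu_np^n+\lambda n+\nu_n$, with $\lambda\in\mathbb Q$ and periodic $\mu_n,\nu_n\in\mathbb Q$. Regular sequences form a $\mathbb Q$-vector space that is stable under shifts of $n$. It contains $\sum_{i\le n}(a_ip^i+b_i)$ whenever $a_i,b_i\in\mathbb Q$ are eventually periodic.

We use Iwasawa's classical formula in the following form. If $M$ is a finitely generated torsion $\Lambda$-module and $m$ is large, then $v(|\omega_mM/\omega_nM|)$ is regular, with constant coefficients. By duality, the same is true of $v(|W^{\Gamma^{p^n}}|)$ for any discrete torsion $\Gamma$-module $W$ for which all these groups are finite.

Return to $A$ and $F_\infty/F$. Replacing $F$ by a layer, we assume from now on that each prime above $p$ is either unramified or totally ramified in $F_\infty$. Fix a basis of $\operatorname{Lie}A$ over $F$. For lattices in a common $\mathbb Q_p$-vector space, $[\,\cdot:\cdot\,]$ denotes the generalised index.

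**Proposition 5.1.** *Let $K$ be the completion of $F$ at a prime above $p$. Put $K_n=F_n\otimes_FK$, with maximal order $\mathcal O_n$. Then $v\big([\mathcal O_n^g:\log A(K_n)]\big)$ is regular.*

*Proof. Unramified case.* The Néron model $\mathcal A$ commutes with unramified base change. The logarithm identifies the kernel of $\mathcal A(\mathcal O_n)\to\mathcal A(\mathcal O_n/p^2)$ with $p^2\mathcal O_n\otimes\operatorname{Lie}\mathcal A$. Hence
$$[\log A(K_n):p^2\mathcal O_n\otimes\operatorname{Lie}\mathcal A]=|\mathcal A(\mathcal O_n/p^2)|\,\big/\,|A(K_n)_{\rm tors}| .$$
Iwasawa's formula applies to both groups on the right. Moreover $v([\mathcal O_n^g:p^2\mathcal O_n\otimes\operatorname{Lie}\mathcal A])$ is a constant times $p^n$.

*Ramified case.* Choose a finite Galois extension $E/K$ over which $A$ has split semistable reduction. After shifting $n$, we may assume that $E_n=EK_n$ is totally ramified of degree $p^n$ over $E$. Then $\Delta=\operatorname{Gal}(E_n/K_n)$ is independent of $n$. Let $\mathcal O_n'$ be the ring of integers of $E_n$, with maximal ideal $\mathfrak m$. The different of $E_n/K_n$ divides $\mathfrak m^a$ for some $a$ independent of $n$ [Ta, §3.2, proof of Proposition 9].

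Let $\mathcal G$ be the identity component of the Néron model over $\mathcal O_E$. For $i\ge0$ put
$$G^i=\ker\big(\mathcal G(\mathcal O'_n)\to\mathcal G(\mathcal O'_n/\mathfrak m^i)\big),\qquad\mathfrak g^i=\mathfrak m^i\otimes\operatorname{Lie}\mathcal G .$$
There are compatible $\Delta$-isomorphisms $G^i/G^{2i}\cong\mathfrak g^i/\mathfrak g^{2i}$. We claim:

$(*)$ For $k>2a$, every invariant of $G^0/G^k$ agrees modulo $G^{k-a}$ with an invariant of $G^0$. The same holds for $\mathfrak g$.

Indeed, $\mathfrak m^{-a}$ contains an element of trace $1$. So a $\Delta$-cocycle in $G^k/G^{2k}$ becomes a coboundary in $G^{k-a}/G^{2k-2a}$. A lift of the given invariant can therefore be corrected by an element of $G^{k-a}$ so as to be invariant modulo $G^{2k-2a}$. Since $2k-2a>k$, this process converges. The same argument applies to $\mathfrak g$.

For $i>a$, apply $(*)$ with $k=i+a+1\le2i$. It shows that $(G^i)^\Delta$ and $(\mathfrak g^i)^\Delta$ have the same image in $G^i/G^{i+1}=\mathfrak g^i/\mathfrak g^{i+1}$. For $i$ large, the logarithm identifies $G^i$ with $\mathfrak g^i$. Consequently
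$$[\log A(K_n):(\mathfrak g^0)^\Delta]=\frac{|I_n|}{|A(K_n)_{\rm tors}|}\cdot\frac{[(G^0)^\Delta:(G^{a+1})^\Delta]}{[(\mathfrak g^0)^\Delta:(\mathfrak g^{a+1})^\Delta]},\tag{5.1}$$
where $I_n$ is the image of $A(K_n)$ in the component group $\Phi_n=A(E_n)/G^0$. Also
$$[\mathcal O_n^g:(\mathfrak g^0)^\Delta]^{|\Delta|}=[\mathcal O_E^g:\operatorname{Lie}\mathcal G]^{p^n}\,[\mathfrak g^0:\mathcal O_n'(\mathfrak g^0)^\Delta].\tag{5.2}$$
Using dual bases for the trace form, one sees that $\mathcal O_n'(\mathfrak g^0)^\Delta\supset\mathfrak g^a$.

By $(*)$, the last factors in (5.1) and (5.2) depend only on the $\mathcal O_E$-algebra $\mathcal O'_n/\mathfrak m^{2a+1}$ with its $\Delta$-action. For large $n$, the ring $\mathcal O_E$ acts on it through $k_E$. Moreover, the norm induces a $\Delta$-equivariant ring isomorphism
$$\mathcal O'_{n+1}/\mathfrak m^{2a+1}\to\mathcal O'_n/\mathfrak m^{2a+1}$$
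which is the Frobenius on $k_E$ [Wi, §2.2]. So these two factors are eventually periodic.

Iwasawa's formula handles $A(K_n)_{\rm tors}$, and only $I_n$ remains. By [SGA7, IX, §11], there are lattices $M'\subset M$ such that $\Phi_n=p^{-n}M/M'$, compatibly in $n$. The group $\operatorname{Gal}(E_n/E)$ acts trivially on $\Phi_n$. Taking norms gives
$$pI_{n+1}\subset I_n\subset I_{n+1},\qquad|\Delta|\,\Phi_n^\Delta\subset I_n .$$
Let $D\cong(\mathbb Q_p/\mathbb Z_p)^q$ be the divisible part of $(\bigcup\Phi_n)^\Delta$. It has finite index, so the image of $I_n$ modulo $D$ stabilises.

The numbers $|I_n\cap D|\,p^{-qn}$ are powers of $p$. They are non-increasing by the first inclusion. They are bounded away from $0$ by the last one, since $D[p^n]\subset\Phi_n^\Delta$. So they are eventually constant, and $v(|I_n|)$ is regular. ∎

## 6. Proof of Theorem A

### 6.1. Towers

A *tower* is a projective system of finitely generated $\Lambda/\omega_n$-modules $M_n$ such that $M_{n+1}/\omega_n\to M_n$ becomes an isomorphism after inverting $p$. Kernels and cokernels of morphisms of towers are towers. Write $M(\zeta_n)=M_n\otimes_\Lambda C$, where $\gamma\mapsto\zeta_n$. This functor is exact, and
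$$\operatorname{rank}M_n-\operatorname{rank}M_{n-1}=(p^n-p^{n-1})\dim M(\zeta_n).$$

A tower is *bounded* if its ranks are bounded. In that case fix a large $m$ and put
$$\operatorname{len}_n(M)=v\big(|\ker(M_n\to M_m)|\big)-v\big(|\operatorname{coker}(M_n\to M_m)|\big).$$
Up to a constant, this is independent of $m$ and additive in exact sequences. For a morphism $u$ with bounded kernel and cokernel, put
$$\operatorname{ind}_n(u)=\operatorname{len}_n(\operatorname{coker}u)-\operatorname{len}_n(\ker u).$$
This is additive under composition.

Let $M$ be a finitely generated $\Lambda$-module. The groups $M[\omega_n]$, with transition maps $\omega_{n+1}/\omega_n$, form a bounded tower. Its length is regular, because the groups stabilise and the transition maps become multiplication by $p$. If $M$ is torsion, the tower $(M/\omega_n)$ has regular length by Iwasawa's formula.

Now let $H^i_n$ be the cohomology of a Galois lattice along the layers of a $\mathbb Z_p$-extension, either global with restricted ramification or semilocal. The modules $\mathbb H^i=\varprojlim H^i_n$ are finitely generated over $\Lambda$, and there are exact sequences of towers
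$$0\to\mathbb H^i/\omega_n\to H_n^i\to\mathbb H^{i+1}[\omega_n]\to0 .\tag{6.1}$$
This has two consequences.

**(T1)** If the tower $(H_n^i)$ is bounded, its length is regular.

**(T2)** If $Y\subset\mathbb H^1$ is free and $\mathbb H^1/Y$ is torsion, then $Y/\omega_n\to H_n^1$ has bounded kernel and cokernel, and regular index.

For (T2), combine (6.1) with the exact sequence
$$0\to\mathbb H^1[\omega_n]\to(\mathbb H^1/Y)[\omega_n]\to Y/\omega_n\to\mathbb H^1/\omega_n\to(\mathbb H^1/Y)/\omega_n\to0 .$$

### 6.2. Global duality and a reference tower

Let $T=T_p(A^t)$, where $A^t$ is the dual abelian variety. Let $\Sigma$ consist of the places above $p\infty$ and the places of bad reduction. Put
$$H^i_n=H^i(F_\Sigma/F_n,T),\qquad\mathcal X_n=\operatorname{Sel}_{p^\infty}(A/F_n)^\vee,\qquad\mathcal F_n=F_n\otimes\mathbb Q_p .$$
Let $\mathcal S_n$ be the compact Selmer group of $A^t$ over $F_n$, and let $Q_n$ be the quotient of $H^1(\mathcal F_n,T)$ by the Kummer image. At places $w\nmid p$, the Kummer image is all of $H^1(F_{n,w},T)$. Poitou–Tate duality therefore gives an exact sequence of towers
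$$0\to\mathcal S_n\to H_n^1\to Q_n\to\mathcal X_n\to H_n^2\to\bigoplus_{w\mid\Sigma}H^2(F_{n,w},T)\to A(F_n)[p^\infty]^\vee\to0 .\tag{6.2}$$
The last two groups are finite.

For each completion $K$ of $F$ above $p$, we have $\operatorname{Hom}_{G_K}(T,C)=K\otimes\operatorname{Lie}A$. So our basis of $\operatorname{Lie}A$ gives a map $\exp^*:H^1(\mathcal F_n,T)\to\mathcal F_n^g$. By local duality and [BK, §3; Ka1, II.1.4.1], it identifies $Q_n$ with the dual of the lattice $\log A(\mathcal F_n)$ under the trace form. Corestriction becomes the trace.

To eliminate the constants $\kappa_n$, we define a second tower of lattices $Q_n^0\subset\mathcal F_n^g$, one prime at a time, in the notation of Proposition 5.1.

* At an unramified prime, take $\mathcal O_n^g$. Choose trace-compatible $\xi_n\in\mathcal O_n$ with $\xi_0=1$. By the integral normal basis theorem and Nakayama's lemma, $\xi_n$ is a basis of $\mathcal O_n$ over $\mathcal O_K\otimes\Lambda/\omega_n$. Put $Y^0_K=\varprojlim\mathcal O_n^g$.
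* At a ramified prime, take $\exp^*H^1(K_n,\mathbb Z_p)^g$. This is the dual of $(\log\mathcal O_n^\times)^g$. Choose a free submodule $Y_K^0\subset\varprojlim H^1(K_n,\mathbb Z_p)^g$ of full rank $g[K:\mathbb Q_p]$.

Put $Y^0=\bigoplus Y_K^0$. It is free of rank $k_F:=g[F:\mathbb Q]$. At a ramified prime, the kernel of $\exp^*$ on $H^1(K_n,\mathbb Z_p)$ is the group $\mathbb Z_p$ of unramified classes, with transition maps $p$. So by (T2),
$$\operatorname{ind}_n(Y^0/\omega_n\to Q_n^0)\ \text{ is defined and regular}.\tag{6.3}$$
At a ramified prime we also have $[\mathcal O_n:\log\mathcal O_n^\times]=|k_K|\cdot|\mu_{p^\infty}(K_n)|$. At an unramified prime, the different of $K_n/\mathbb Q_p$ is generated by that of $K/\mathbb Q_p$. So Proposition 5.1 shows that
$$v([Q_n:Q_n^0])\ \text{ is regular}.\tag{6.4}$$

### 6.3. Matrices of resolvents

Extend each embedding $\tau:F\to C$ to $\bar F$, and put $r_{\tau,n}(x)=\sum_{i<p^n}\zeta_n^{-i}\tau(\gamma^ix)$. Together these maps identify $\mathcal F_n^g\otimes_\Lambda C$ with $C^{k_F}$.

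For $z_1,\dots,z_k\in\varprojlim H^1(\mathcal F_n,T)$, let $R_n$ be the $k_F\times k$ matrix whose columns are the images of the $\exp^*(z_{i,n})$. Define $R_n^0$ in the same way from a basis of $Y^0$. By (6.3), $R_n^0$ is invertible for large $n$.

**Proposition 6.1.** *The rank of $R_n$ is eventually periodic. If $k=k_F$ and $R_n$ is invertible for large $n$, then there are periodic $a_n,b_n\in\mathbb Q$ with*
$$v(\det R_n/\det R_n^0)=a_n+b_np^{-n}\qquad(n\gg0).$$

*Proof.* For each $\tau$ we produce a representation $V_\tau$ with weights in $\{0,1\}$, a surjection $h_\tau:C\otimes V_\tau\to C^g$ whose kernel is the part of weight $1$, and elements $y_{\tau,i}\in\mathbf B^\dagger\otimes V_\tau$, such that for large $n$
$$h_\tau(\theta_ny_{\tau,i})=\kappa_{\tau,n}\,r_{\tau,n}(\exp^*z_{i,n}),\qquad\kappa_{\tau,n}\in C^\times.$$
We do the same for the basis of $Y^0$, with the same constants $\kappa_{\tau,n}$. Let $K$ be the closure of $\tau F$.

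If the prime defined by $\tau$ ramifies, apply Theorem C to $V_p(A^t)$ and to $\mathbb Q_p^g$.

If it is unramified, the proof of Proposition 5.1 shows that the corresponding component of $Q_n$ lies in $p^{-a}\mathcal O_n^g$, for a fixed $a$. So there are $f_i\in\Lambda\otimes_{\mathbb Z_p}K^g$ with $\exp^*z_{i,n}=f_i\,\xi_n$ for all $n$. Take
$$V_\tau=K^g,\qquad y_{\tau,i}=f_i(\pi),\qquad\kappa_{\tau,n}=r_{\tau,n}(\xi_n)^{-1},$$
and let $h_\tau$ be induced by the inclusion $K\subset C$. Let $G_K$ act on $K^g$ by $\chi\chi_{\rm LT}^{-1}$, where $\chi_{\rm LT}$ is a Lubin–Tate character of $K$. This character has weight $0$ at the inclusion $K\subset C$ and weight $1$ at the other embeddings, as required. The basis of $Y^0$ is treated identically.

Put $\mathcal V=\bigoplus V_\tau$, a Hodge–Tate representation of an open subgroup of $G_{\mathbb Q_p}$. Put $h=\bigoplus h_\tau$ and $y_i=(y_{\tau,i})_\tau$. The matrix with columns $h(\theta_ny_i)$ is $R_n$ with its rows scaled by the $\kappa_{\tau,n}$.

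Since all weights of $\mathcal V$ are $0$ or $1$, the kernel of $\wedge^lh$ is the sum of the components of non-zero weight in $C\otimes\wedge^l\mathcal V$. Apply Lemma 2.1 to all the elements $y_{i_1}\wedge\dots\wedge y_{i_l}$. This proves the statement about ranks.

For $l=k_F$, the lemma shows that $v(\det R_n)+g\sum_\tau v(\kappa_{\tau,n})$ has the stated form. The same holds for $R_n^0$. Subtracting finishes the proof. ∎

### 6.4. Proof of (a)

Let the $z_i$ be the localisations of a finite set of generators of $\mathbb H^1$. By (6.1), $H^i(\zeta_n)=\mathbb H^i\otimes_\Lambda C$ for large $n$. So (6.2) gives
$$\frac{s_n-s_{n-1}}{p^n-p^{n-1}}=\dim\mathcal X(\zeta_n)=k_F-\operatorname{rank}R_n+\operatorname{rank}_\Lambda\mathbb H^2\qquad(n\gg0).$$
This is eventually periodic by Proposition 6.1. ∎

### 6.5. Proof of (b)

Suppose that $s_n=s_\infty$ for $n\ge m$.

*The Selmer towers.* The kernels of the restriction maps $\operatorname{Sel}_{p^\infty}(A/F_m)\to\operatorname{Sel}_{p^\infty}(A/F_n)$ increase with $n$ and lie in $H^1(\Gamma^{p^m},A(F_\infty)[p^\infty])$. This group is finite, because $A(F_\infty)[p^\infty]$ is cofinitely generated over $\mathbb Z_p$ with finite invariants. So the kernels stabilise.

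Restriction is onto on divisible parts. Its cokernel is therefore the cokernel on the finite quotients modulo divisible parts, and the order of the image on those quotients is eventually constant. Thus
$$\operatorname{len}_n(\mathcal X)=e_n+\text{const}\qquad(n\gg0).\tag{6.5}$$

The group $\mathcal S_n$ is an extension of $T_p\operatorname{Sel}_{p^\infty}(A^t/F_n)$ by $A^t(F_n)[p^\infty]$. The Tate module has rank $s_\infty$, since $A^t$ is isogenous to $A$. By the preceding argument for $A^t$, restriction from level $m$ on these Tate modules has cokernel of eventually constant order. Since $\operatorname{cor}\circ\operatorname{res}=p^{n-m}$, their length is $-s_\infty n+\text{const}$. So $\operatorname{len}_n(\mathcal S)$ is regular.

*Reduction to an index.* By (6.2), the tower $(H_n^2)$ is bounded, and $\mathbb H^1$ has rank $k_F$. Choose a free submodule $Y\subset\mathbb H^1$ of that rank, and form $R_n$ from a basis of $Y$.

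The last three towers in (6.2) have regular length, by (T1) and Iwasawa's formula. Together with (T2) and (6.5), this shows that
$$e_n-\operatorname{ind}_n(Y/\omega_n\to Q_n)\ \text{ is regular}.\tag{6.6}$$
The morphism $Y/\omega_n\to Q_n$ has bounded cokernel. Increasing $m$, we may assume that $R_i$ and $R_i^0$ are invertible for $i>m$.

*Computation of the index.* Write $Y_n=Y/\omega_n$, and let a prime denote the kernel of the transition map from level $n$ to level $m$. Then $Y_n'$, $Y_n^{0\prime}$, $Q_n'$ and $Q_n^{0\prime}$ are lattices in the same space $(\mathcal F_n^g)'$. By the snake lemma,
$$\operatorname{ind}_n(Y_n\to Q_n)=v([Q_n':Y_n'])-v([Q_m:\operatorname{Tr}Q_n]),$$
and likewise for $Y^0$ and $Q^0$. Moreover
$$[Q_n:Q_n^0]=[Q_n':Q_n^{0\prime}]\,[\operatorname{Tr}Q_n:\operatorname{Tr}Q_n^0].$$

Both $Y_n'$ and $Y_n^{0\prime}$ are images of $(\omega_m\Lambda/\omega_n\Lambda)^{k_F}$. The resulting automorphism of $(\mathcal F_n^g)'$, carrying $Y_n^{0\prime}$ to $Y_n'$, has determinant $\det R_i/\det R_i^0$ on the $\mathbb Q_p(\zeta_i)$-component. Combining these facts, we obtain, up to a constant,
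$$\operatorname{ind}_n(Y_n\to Q_n)=\operatorname{ind}_n(Y^0_n\to Q^0_n)+v([Q_n:Q^0_n])+\sum_{m<i\le n}(p^i-p^{i-1})\,v\Big(\frac{\det R_i}{\det R_i^0}\Big).$$
The three terms on the right are regular by (6.3), (6.4) and Proposition 6.1. By (6.6), $e_n$ is regular. ∎

### 6.6. Proof of Corollary B

(1) The coranks $s_n$ are bounded by the theorems of Kato and Rohrlich [Ka2, Theorems 13.5 and 14.2]. These say that, in such a tower, the twisted central $L$-values vanish for only finitely many characters, and that the isotypic part of the Selmer group is finite whenever they do not vanish.

(2) Over $\mathbb Z_{p^2}$, the formal group of $A$ is a Lubin–Tate group of height two. The two Hodge–Tate lines in $C\otimes V_pA$ are the eigenlines for its endomorphisms, so they are defined over $\mathbb Q_{p^2}$. By the last sentence of Lemma 2.1, Proposition 6.1 holds with period $2$. In Proposition 5.1 we may take $E=K$, and then all the other regular sequences in the proof have constant coefficients. ∎
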